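\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\Large\bf Finite time blow-up for nonlinear half-wave\\ and boson star equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove finite time blow-up for the focusing equation
$$iu_t=\sqrt{-\Delta+m^2}\,u-F(u),\qquad x\in\R^N,\quad m\ge0,$$
where $F$ is a pure power or the gravitational Hartree term, in the following cases. (i) For $F(u)=|u|^{p-1}u$, $N\ge2$ and $1+2/N\le p<3$, every radial solution of negative energy blows up. So does every radial solution starting in the unstable set below the ground state. This excludes the infinite time growth left open by earlier virial arguments, for all powers from the mass-critical one through the energy-subcritical range. (ii) For the cubic equation on the line, even solutions of negative energy blow up if their mass is less than twice the critical mass. (iii) Without any symmetry, solutions of the boson star equation and of the mass-critical half-wave equation blow up if the mass is slightly supercritical and the energy and momentum satisfy $E+|P|<0$. In particular, boson stars collapse for an open set of data in the energy space. The proofs combine the potential well method with a virial functional whose radius shrinks to zero.
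\\[1.2ex]
\emph{AMS Subject Classification (2020)}: 35B44; 35Q55; 35R11; 35Q85.
\\[1.1ex]
\emph{Keywords}: half-wave equation; boson star; finite time blow-up; potential well; Nehari manifold
\end{abstract}

\section{Introduction}

Let $N\ge1$, $m\ge0$ and $D_m=\sqrt{-\Delta+m^2}$. This paper deals with the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{array}{l}
iu_t=D_mu-F(u),\qquad t>0,\ x\in\R^N,\\[1ex]
u(0,x)=u_0(x),
\end{array}\right.
\end{equation}
for a complex valued function $u$ and one of the two focusing nonlinearities
\begin{align*}
{\rm(P)}\quad &F(u)=|u|^{p-1}u,\qquad p\ge1+2/N,\\
{\rm(H)}\quad &F(u)=(|x|^{-1}*|u|^2)\,u,\qquad N=3.
\end{align*}
Case (P) is the half-wave equation if $m=0$ and the semirelativistic Schr\"odinger equation if $m>0$. Case (H) is the boson star equation.

\subsection{Background}

The potential well method of Payne and Sattinger \cite{PS}, combined with the concavity argument of Levine \cite{Lev}, is a basic tool for proving blow-up. The hypotheses of Theorem \ref{rad} are modelled on the form it takes in the work of Chen, Sun, Xiu and Zhang \cite{CSXZ} on the nonlocal Kirchhoff equation. They use fiber maps to find an invariant unstable set and to bound the quadratic part of the energy from below on it. When two terms of the energy have the same homogeneity, a best constant decides which one dominates. A positive term left over in the virial identity then closes a differential inequality that has no global solution.

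For the Schr\"odinger equation, the corresponding virial arguments are due to Glassey \cite{G} and, in localized form, to Ogawa and Tsutsumi \cite{OT}. For \eqref{eq} they meet a specific obstruction: momentum and kinetic energy both contain one derivative. The differential inequality for a localized virial functional is therefore linear, and it gives only exponential growth. The known results are as follows.

$\bullet$ For the dispersion $(-\Delta)^s$ with $1/2<s<1$, Boulenger, Himmelsbach and Lenzmann \cite{BHL} proved finite time blow-up of radial solutions for mass-supercritical powers, when $N\ge2$ and $p<1+4s$. Nguyen and Dinh \cite{ND} recently treated the mass-critical power. Both works exclude $s=1/2$.

$\bullet$ For the half-wave equation with $N\ge2$ and $1+2/N<p<1+2/(N-1)$, Bellazzini, Georgiev and Visciglia \cite{BGV} proved instability of ground states by inflation of norms. Their argument does not decide whether the radial solutions in question exist for all time.

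$\bullet$ For the mass-critical half-wave equation, minimal mass blow-up solutions were constructed by Krieger, Lenzmann and Rapha\"el \cite{KLR} for $N=1$ and by Georgiev and Li \cite{GL} for $N=2,3$. The first result for negative energy is due to Park \cite{Pa}. It concerns even data on the line with mass slightly above the critical mass. Kim, Kwon and Park \cite{KKP} obtained a log-log upper bound on the rate in that setting.

$\bullet$ Solutions of the boson star equation are global below the Chandrasekhar mass \cite{Le,LY}. Fr\"ohlich and Lenzmann \cite{FL} proved that smooth, compactly supported, radial data of negative energy blow up. Their proof relies on Newton's theorem, and removing the symmetry has been an open problem; see also \cite{LL}.

\medskip
We obtain three results. First, we settle the radial blow-up problem for the half-wave equation in dimensions $N\ge2$, for $1+2/N\le p<3$ and with no restriction on the mass. This range contains every mass-critical or mass-supercritical power below the energy-critical power $1+2/(N-1)$, and also that power when $N\ge3$. Second, on the line we replace the smallness condition of \cite{Pa} by the explicit bound of twice the critical mass. Third, for the mass-critical problems, including (H), we prove a blow-up criterion that requires no symmetry. To our knowledge it gives the first open set of collapsing data for these equations.

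The results are stated in Section 2. Section 3 studies the virial functional, and Section 4 contains the variational estimates. The theorems are proved in Section 5. Section 6 shows that their hypotheses can be met.

\subsection{Notations and functional settings}

We write $\langle f,h\rangle=\int\bar fh\,dx$ and $j(u)=\im(\bar u\nabla u)$. Put
$$\sigma=\frac{p-1}2,\quad q=N\sigma\quad\text{in case (P)},\qquad\qquad p=3,\quad\sigma=q=1\quad\text{in case (H)}.$$
The problem is {\bf mass-critical} if $q=1$ and {\bf mass-supercritical} if $q>1$. Let
$$K_m(u)=\|D_m^{1/2}u\|_2^2,\qquad K=K_0,$$
and, in the cases (P) and (H) respectively,
$$\Pi(u)=\frac1{\sigma+1}\int|u|^{p+1}dx,\qquad \Pi(u)=\frac12\iint\frac{|u(x)|^2|u(x')|^2}{|x-x'|}\,dx\,dx'.$$
The mass, energy and momentum are
$$M(u)=\|u\|_2^2,\qquad E(u)=K_m(u)-\Pi(u),\qquad P(u)=\int j(u)\,dx.$$

Let $J=K-\Pi$, so that $J\le E$. For $u_\lambda=\lambda^{N/2}u(\lambda\,\cdot)$, the fiber map and the Nehari functional are
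\begin{equation}\label{fiber}
J(u_\lambda)=\lambda K(u)-\lambda^q\Pi(u),\qquad I(u)=K(u)-q\Pi(u).
\end{equation}
In case (P) with $(N-1)\sigma\le1$, the Gagliardo--Nirenberg inequality reads
\begin{equation}\label{GN}
\Pi(u)\le C\,M(u)^{1-(N-1)\sigma}K(u)^{q},\qquad u\in H^{1/2}.
\end{equation}
If also $q>1$, the depth of the potential well at mass $M>0$ is
$$d(M)=\inf\{J(u):\ u\in H^{1/2},\ M(u)=M,\ I(u)=0\}.$$
On this set $J=(1-1/q)K$, and $K$ is bounded away from zero by \eqref{GN}. Hence $d(M)>0$.

If $q=1$, in case (P) or (H), the {\bf critical mass} $M_c\in(0,\infty)$ is the largest number such that
\begin{equation}\label{GNc}
\Pi(u)\le\big(M(u)/M_c\big)^\sigma K(u),\qquad u\in H^{1/2}.
\end{equation}
It is the mass of the ground state, and in case (H) it is the Chandrasekhar mass.

Finally, for $R>0$ we define
\begin{equation}\label{V}
X_R(x)=\frac{Rx}{R+|x|},\qquad V_R(u)=\int X_R\cdot j(u)\,dx.
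\end{equation}
Constants $C$ depend only on $N$ and $F$, unless a subscript indicates otherwise.

\section{Main results}

By a {\bf solution} on $[0,T)$, $0<T\le\infty$, we mean a function
\begin{equation}\label{class}
u\in C([0,T);H^1\cap L^{2p})\cap C^1([0,T);L^2)
\end{equation}
satisfying \eqref{eq}. Both $D_mu$ and $F(u)$ are then continuous in $L^2$, and direct differentiation shows that $M$, $E$ and $P$ are conserved. Our theorems show that $T<\infty$ for any such solution, however it was constructed. We recall where solutions come from.

$\bullet$ In case (H), $F$ is locally Lipschitz on $H^s$ for each $s\ge1/2$, so data in $H^s$ have a unique maximal solution. Its lifespan does not depend on $s$. If the lifespan is finite, the $H^{1/2}$ norm tends to infinity \cite{Le}.

$\bullet$ In case (P) with $N\ge2$ and $p<1+2/(N-1)$, radial $H^1$ data have a radial solution for a time depending only on their $H^1$ norm \cite{BGV}. Here $H^1\subset L^{2p}$. A finite lifespan then means that the $H^1$ norm tends to infinity.

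$\bullet$ In case (P) with $s\ge1$ and $N/2<s<p$, the usual fixed point argument works in $H^s$ without symmetry. This covers all our powers when $N\le3$.

\subsection{Invariant sets under the flow of \eqref{eq}}

The first statement is standard. It corresponds to Theorem 2.1 and Corollary 3.6 of \cite{CSXZ}; see also \cite{BGV,BHL}.

\begin{prop}\label{inv}
In case {\rm(P)}, let $N\ge2$ and $1+2/N<p\le1+2/(N-1)$. Let $u$ be a solution with $M>0$ and $E<d(M)$. Then $I(u(t))$ never vanishes. If $I(u_0)<0$, then
\begin{equation}\label{low}
(q-1)K(u(t))>q\,d(M)\qquad\text{for all }t\in[0,T).
\end{equation}
If $I(u_0)>0$, the opposite strict inequality holds for all $t\in[0,T)$.
\end{prop}

\subsection{The symmetric case}

\begin{thm}\label{rad}
{\rm(}Blow-up of radial solutions{\rm)} In case {\rm(P)}, let $N\ge2$, $1+2/N\le p<3$ and
$$\gamma=\frac{(N-1)(p-1)}{3-p}\ge1 .$$
There is $B=B(N,p,M)$ such that a radial solution on $[0,T)$ of mass $M>0$ has $T<\infty$ in each of the following cases{\rm:}

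$(h1)$ $E<0$;

$(h2)$ $1+2/N<p\le1+2/(N-1)$, \ $0\le E<d(M)$ \ and \ $I(u_0)<0$;

$(h3)$ $E$ is arbitrary and $-V_R(u_0)>B\,(R|E|+1+R^{1-\gamma})$ for some $R>0$.
\end{thm}

\begin{rmk}
Let $m=0$ and $p<1+2/(N-1)$. Let $Q$ be the positive radial solution of $D_0Q+Q=Q^p$ that optimizes \eqref{GN}; see \cite{FLS}. Then $I(Q)=0$. The energy $E(Q)$ equals $0$ if $q=1$ and $d(M(Q))$ if $q>1$. For $\lambda>1$, Theorem \ref{rad} applies to the data $\lambda Q$ in the first case and $Q_\lambda$ in the second. Thus the standing wave $e^{it}Q$ is unstable by finite time blow-up.
\end{rmk}

\begin{thm}\label{even}
{\rm(}Blow-up on the line{\rm)} In case {\rm(P)}, let $N=1$ and $p=3$. Let $u$ be a solution on $[0,T)$ which is even or odd in $x$. If $E<0$ and $M<2M_c$, then $T<\infty$.
\end{thm}

\subsection{The mass-critical case without symmetry}

\begin{thm}\label{nonrad}
Consider case {\rm(H)}, or case {\rm(P)} with $N\ge1$ and $p=1+2/N$. For each $\kappa>0$ there is $\delta>0$, independent of $m$, such that every solution on $[0,T)$ with
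\begin{equation}\label{cond}
M<M_c+\delta,\qquad E+\kappa|P|<0
\end{equation}
has $T<\infty$.
\end{thm}

\begin{coro}\label{boson}
{\rm(}Stable collapse of boson stars{\rm)} In case {\rm(H)}, let $u_0\in H^{1/2}(\R^3)$ satisfy \eqref{cond}. Then the maximal solution has a finite lifespan $T$, and $\|u(t)\|_{H^{1/2}}\to\infty$ as $t\to T$. These data form an open subset of $H^{1/2}$, which contains functions of every mass in $(M_c,M_c+\delta)$.
\end{coro}

Table 1 collects the criteria.

\begin{table}[ht]
\centering
\caption{Sufficient conditions for finite time blow-up}\medskip
\begin{tabular}{|c|c|c|c|}
\hline
Nonlinearity & Symmetry & Initial data & Result\\
\hline
(P), $N\ge2$, $1+\frac2N\le p<3$ & radial & $(h1)$, $(h2)$ or $(h3)$ & Theorem \ref{rad}\\
(P), $N=1$, $p=3$ & even or odd & $E<0$, $M<2M_c$ & Theorem \ref{even}\\
(P) with $p=1+\frac2N$, or (H) & none & \eqref{cond} & Theorem \ref{nonrad}\\
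\hline
\end{tabular}
\end{table}

\subsection{Comments on our results}

1. \emph{The method.} Truncating the virial identity leaves a weighted kinetic energy $G_R$ with a favourable sign. For the field \eqref{V} the weight vanishes to first order at the origin. With this order, $G_R$ controls $|V_R|/R$, and the localization errors are still controlled by the mass. At the critical exponent, \cite{CSXZ} compares the two leading terms of the energy through a best constant. We make a similar comparison separately on each small ball away from the centre. The resulting inequality has the form $\psi'\gtrsim|\psi|/R$, up to errors, for $\psi=-V_R$. It is linear, but it remains true when $R$ decreases at a small constant speed, and then $\int dt/R$ diverges in finite time. It also remains true when the centre moves slowly, and this removes the symmetry.

2. \emph{Borrowed ideas.} Absorbing the nonlinear error into the truncation term goes back to \cite{OT}. That term is also exploited in the recent radial results for fractional and biharmonic equations \cite{ND,Bi}. Liu \cite{Li} has recently excluded infinite time growth for the radial Zakharov system by a localized virial identity. Shrinking cut-offs are familiar from energy estimates in cones, and we claim no priority for that device. We use the half-space extension \cite{CS} where \cite{BHL} uses a resolvent formula. The regime \eqref{cond} is modelled on that of Merle and Rapha\"el \cite{MR}, and Lemma \ref{compact} is a standard compactness statement in the spirit of Weinstein \cite{W}. We need no spectral information about the ground state.

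3. \emph{What is not proved.} Unlike \cite{Pa,KKP}, we obtain no blow-up rate. We do not treat $p\ge3$ for $N\ge2$, or $p>3$ for $N=1$. Without symmetry, we do not show that negative energy alone forces blow-up: both conditions in \eqref{cond} are used.

\section{Structure of the localized virial functional}

\subsection{Extension to the half-space}

Let $\HH=\R^N\times(0,\infty)$, with points $Z=(x,\tau)$, and let $\rho=|Z|$. On $\HH$, the symbols $\nabla$ and $\Delta$ refer to all $N+1$ variables. For $u\in H^1$ put $U(\cdot,\tau)=e^{-\tau D_m}u$. Then $\Delta U=m^2U$ and $-U_\tau(\cdot,0)=D_mu$. For a test function $W$, Green's formula gives
\begin{equation}\label{green}
\langle D_mu,W(\cdot,0)\rangle=\int_\HH\big(\nabla\bar U\cdot\nabla W+m^2\bar UW\big).
\end{equation}
We also recall the trace inequality
\begin{equation}\label{trace}
K(W(\cdot,0))\le\int_\HH|\nabla W|^2,\qquad W\in H^1(\HH).
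\end{equation}
When integrating by parts on $\HH$ we may assume $\hat u\in C_c^\infty(\R^N\setminus\{0\})$, so that $U$ is smooth and rapidly decreasing. Such $u$ are dense in $H^1$. The next lemma shows that all quadratic forms in this section are continuous on $H^1$.

\begin{lem}\label{ext}
For $u\in H^1$,
\begin{gather}
\int_\HH\big(|\nabla U|^2+m^2|U|^2\big)=K_m(u),\qquad
\int_\HH\tau\big(|\nabla U|^2+m^2|U|^2\big)=\frac12M(u),\label{LP}\\
\int_\HH\frac{|U|^2}{\rho}\le8M(u).\label{hardy}
\end{gather}
\end{lem}

\begin{proof}
The identities \eqref{LP} follow from Plancherel's theorem. The field $Y=\frac\tau\rho e_\tau+\frac\tau{\rho^2}Z$ vanishes for $\tau=0$ and satisfies
$$|Y|\le\frac{2\tau}\rho,\qquad \dv Y=\frac1\rho-\frac{\tau^2}{\rho^3}+\frac{N\tau}{\rho^2}\ge\frac1\rho .$$
Integrating by parts and using $\tau\le\rho$, we get
$$\int_\HH\frac{|U|^2}\rho\le4\int_\HH\frac\tau\rho|U||\nabla U|
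\le4\Big(\int_\HH\frac{|U|^2}\rho\Big)^{1/2}\Big(\int_\HH\tau|\nabla U|^2\Big)^{1/2}.$$
This proves \eqref{hardy} on the dense class. Fatou's lemma gives the general case.
\end{proof}

For $R>0$ we introduce
$$\phi(\rho)=\frac R{R+\rho},\qquad g(\rho)=1-\phi(\rho)=\frac\rho{R+\rho},\qquad G_R(u)=\int_\HH g\,|\nabla U|^2 .$$
On $\R^N$ these weights are evaluated at $\rho=|x|$. Thus $X_R=\phi x$, and
\begin{equation}\label{weights}
\rho g'=-\rho\phi'=g\phi,\qquad g\le\rho/R .
\end{equation}

\subsection{Estimates of the momentum terms}

\begin{lem}\label{mom}
For $u\in H^1$, $R>0$ and $c\in\R^N$,
\begin{align}
|V_R(u)|&\le2R\,G_R(u)+CM(u),\label{m1}\\
\Big|\int\partial_RX_R\cdot j(u)\,dx\Big|&\le2G_R(u)+CM(u)/R,\label{m2}\\
\Big|\int(c\cdot\nabla)X_R\cdot j(u)\,dx-c\cdot P(u)\Big|&\le|c|\,\big(4G_R(u)+CM(u)/R\big).\label{m3}
\end{align}
\end{lem}

\begin{proof}
Let $Y:\overline\HH\to\R^N$ satisfy $|Y|\le g$ and $|\nabla Y|\le Cg/\rho$. We integrate $-\partial_\tau[Y\cdot\im(\bar U\nabla_xU)]$ over $\HH$, and integrate by parts in $x$ the term containing $\nabla_xU_\tau$. This gives
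$$\int Y(x,0)\cdot j(u)\,dx=\int_\HH\Big[-2Y\cdot\im(\bar U_\tau\nabla_xU)-Y_\tau\cdot\im(\bar U\nabla_xU)+(\dv_xY)\im(\bar UU_\tau)\Big].$$
The first term is at most $G_R(u)$ in absolute value. By \eqref{weights} and \eqref{hardy}, the other two are bounded by
$$C\int_\HH\frac g\rho|U||\nabla U|\le G_R(u)+C\int_\HH\frac g{\rho^2}|U|^2\le G_R(u)+\frac{CM(u)}R .$$
We apply this to
$$Y=\frac{g\,x}\rho,\qquad Y=\frac{g^2x}\rho,\qquad Y=\frac g2\Big(c+\phi\,\frac{(c\cdot x)x}{\rho^2}\Big)\quad\text{with }|c|=1 .$$
The boundary values are $X_R/R$, \ $\partial_RX_R$ \ and \ $\frac12(c-(c\cdot\nabla)X_R)$, respectively.
\end{proof}

\subsection{The localized Nehari functional}

Let $\Lambda_R=X_R\cdot\nabla+\frac12\dv X_R$. The operator $-i\Lambda_R$ is symmetric on $H^1$, and $V_R(u)=\langle u,-i\Lambda_Ru\rangle$. For $u\in H^1\cap L^{2p}$ define
$$S_R(u)=2\re\langle D_mu-F(u),\Lambda_Ru\rangle .$$
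This will be the time derivative of $V_R$. For $m=0$ it is a localized version of $I(u)$. Put
$$w=g\quad\text{if }N\ge2,\qquad\qquad w=g(1+\phi)=1-\phi^2\quad\text{if }N=1 .$$
In the cases (P) and (H) respectively, put
\begin{align*}
\mathcal N_R(u)&=\frac\sigma{\sigma+1}\int g\,(N+\phi)\,|u|^{p+1}dx,\\
\mathcal N_R(u)&=\iint\frac{\max\{g(|x|),g(|x'|)\}}{|x-x'|}\,|u(x)|^2|u(x')|^2dx\,dx' .
\end{align*}

\begin{lem}\label{vir}
For $u\in H^1\cap L^{2p}$ and $R>0$,
$$S_R(u)\le K_m(u)-q\Pi(u)-\int_\HH w|\nabla U|^2+\mathcal N_R(u)+\frac{CM(u)}R .$$
\end{lem}

\begin{proof}
\emph{Step} 1: \emph{the linear term.} Let $H(\rho)=N\phi-g\phi$. On $\tau=0$ we have $H=\dv X_R$ and $H_\tau=0$. On $\HH$ we have
$$\dv(\phi Z)=H+\phi,\qquad|\nabla H|\le C/R,\qquad|\Delta H|\le C/(R\rho).$$
The function $W=\phi Z\cdot\nabla U+\frac12HU$ has boundary value $\Lambda_Ru$. Write $\mathcal E=|\nabla U|^2+m^2|U|^2$ and $U_\rho=\rho^{-1}Z\cdot\nabla U$. By \eqref{green},
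\begin{align*}
2\re\langle D_mu,\Lambda_Ru\rangle
&=\int_\HH\Big[2\phi|\nabla U|^2-2g\phi|U_\rho|^2+\phi Z\cdot\nabla\mathcal E+H\mathcal E+\tfrac12\nabla H\cdot\nabla|U|^2\Big]\\
&=\int_\HH\Big[\phi|\nabla U|^2-\phi m^2|U|^2-2g\phi|U_\rho|^2-\tfrac12(\Delta H)|U|^2\Big].
\end{align*}
The origin contributes no boundary term, since $\nabla H$ is bounded and $N+1\ge2$. Lemma \ref{ext} now gives
\begin{equation}\label{lin}
2\re\langle D_mu,\Lambda_Ru\rangle\le K_m(u)-G_R(u)-\int_\HH\big(2g\phi|U_\rho|^2+m^2|U|^2\big)+\frac{CM(u)}R .
\end{equation}
If $N\ge2$ we discard the last integral.

\emph{Step} 2: \emph{the gain for $N=1$.} Let $a=g\phi$, so that $a\le\min\{1,\rho/R\}$ and $|\nabla a|\le1/R$. Taking $W=\tau aU_\tau$ in \eqref{green} gives
$$0=\int_\HH\Big[2a|U_\tau|^2+2\tau\re\big(U_\tau\nabla a\cdot\nabla\bar U\big)-(a+\tau a_\tau)\mathcal E\Big].$$
By \eqref{LP}, the terms containing the factor $\tau$ are $O(M(u)/R)$. Hence
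$$\int_\HH a\big(|U_\tau|^2-|U_x|^2-m^2|U|^2\big)=O(M(u)/R).$$
Since $N=1$, we also have $\big||U_\rho|^2-|U_x|^2\big|\le C\frac\tau\rho|\nabla U|^2$. Using \eqref{LP} again,
$$\int_\HH a\big(2|U_\rho|^2+m^2|U|^2\big)=\int_\HH a|\nabla U|^2+O(M(u)/R).$$
We insert this in \eqref{lin} and use $g+a=w$. In every dimension we have thus shown
$$2\re\langle D_mu,\Lambda_Ru\rangle\le K_m(u)-\int_\HH w|\nabla U|^2+\frac{CM(u)}R .$$

\emph{Step} 3: \emph{the nonlinear term.} In case (P), $|u|^{p+1}\in W^{1,1}$ and $\dv X_R=N-g(N+\phi)$. Therefore
$$2\re\langle F(u),\Lambda_Ru\rangle=\frac\sigma{\sigma+1}\int(\dv X_R)|u|^{p+1}dx=q\Pi(u)-\mathcal N_R(u).$$
In case (H), the potential $|x|^{-1}*|u|^2$ lies in $W^{1,\infty}$ by Hardy's inequality. Integration by parts and symmetrization give
$$2\re\langle F(u),\Lambda_Ru\rangle=\frac12\iint\frac{(X_R(x)-X_R(x'))\cdot(x-x')}{|x-x'|^3}|u(x)|^2|u(x')|^2dx\,dx' .$$
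The matrix $DX_R$ is symmetric, with eigenvalues $1-g$ and $1-g-g\phi$. On the segment from $x$ to $x'$ they are at least $1-2\max\{g(|x|),g(|x'|)\}$. So the last expression is at least $\Pi(u)-\mathcal N_R(u)$.
\end{proof}

\section{Structure of the potential well away from the centre}

\subsection{The case $q=1$}

For $\mu>0$ and $0<\eta<1$, let $\mathcal A(\mu,\eta)$ be the set of $u\in H^1\cap L^{2p}$ such that
$$\int_{B(y,\eta|y|)}|u|^2dx\le\mu\qquad\text{for all }y\in\R^N\setminus\{0\}.$$
This condition allows an arbitrary amount of mass to concentrate at the origin. Define
$$\mu_*=\begin{cases}M_c&\text{in case (P) with }N=1,\\ \big(\frac N{N+1}\big)^NM_c&\text{in case (P) with }N\ge2,\\ M_c/2&\text{in case (H)}.\end{cases}$$

\begin{prop}\label{crit}
Let $q=1$, $0<\mu<\mu_*$ and $\theta=\frac12\big(1-(\mu/\mu_*)^\sigma\big)$. For $\eta\in(0,1)$ and $M_0>0$ there is $A=A(\mu,\eta,M_0)$ such that
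$$S_R(u)\le E(u)-\theta G_R(u)+A/R$$
for all $R>0$ and all $u\in\mathcal A(\mu,\eta)$ with $M(u)\le M_0$.
\end{prop}

\begin{proof}
The set $\mathcal A(\mu,\eta)$ grows as $\eta$ decreases, so we may take $\eta$ as small as we wish.

\emph{Step} 1: \emph{a covering.} Fix a smooth $\zeta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1-\eta]$ and supported in $[0,1)$. For $y\ne0$ put
$$\zeta_y(Z)=\zeta\Big(\frac{|Z-(y,0)|}{\eta|y|}\Big),\qquad d\nu(y)=\frac{w(|y|)\,dy}{|B(y,\eta|y|)|}.$$
The weight $w$ is increasing and concave, with $w(0)=0$. Hence $w(s\rho)\le sw(\rho)$ for $s\ge1$. Also $g\le w\le2\rho/R$.

If $Z=(x,\tau)\in\operatorname{supp}\zeta_y$, then
$$\frac\rho{1+\eta}\le|y|\le\frac\rho{1-\eta},\qquad|y-x|\le\frac{\eta\rho}{1-\eta},\qquad|\nabla\zeta_y(Z)|\le\frac{C_\eta}\rho .$$
It follows that
\begin{equation}\label{up}
\nu\{y:\ Z\in\operatorname{supp}\zeta_y\}\le(1+C\eta)\,w(\rho).
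\end{equation}
Conversely, let $x\ne0$ and $|x-x'|\le\eta^2|x|$. Suppose that $|y-x|\le(1-3\eta)\eta|x|/(1+\eta)$. Then $|x|/(1+\eta)\le|y|\le(1+\eta)|x|$, and both $|y-x|$ and $|y-x'|$ are at most $(1-\eta)\eta|y|$. Therefore
\begin{equation}\label{down}
\nu\{y:\ \zeta_y(x,0)=\zeta_y(x',0)=1\}\ge(1-C\eta)\,w(|x|).
\end{equation}

\emph{Step} 2: \emph{each piece lies in the well.} The boundary value $\zeta_yu$ of $\zeta_yU$ has mass at most $\mu$. By \eqref{GNc} and \eqref{trace},
$$\Pi(\zeta_yu)\le\Big(\frac\mu{M_c}\Big)^\sigma\int_{\HH\cap\operatorname{supp}\zeta_y}\Big[(1+\eta)|\nabla U|^2+C_\eta\frac{|U|^2}{\rho^2}\Big].$$
We integrate against $\nu$ and use \eqref{up}, the bound $w\le2\rho/R$, and \eqref{hardy}. This gives
\begin{equation}\label{sum}
\Sigma:=\int\Pi(\zeta_yu)\,d\nu(y)\le(1+C\eta)\Big(\frac\mu{M_c}\Big)^\sigma\int_\HH w|\nabla U|^2+\frac{C_\eta M_0}R .
\end{equation}

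\emph{Step} 3: \emph{conclusion.} We claim that
\begin{equation}\label{NS}
\mathcal N_R(u)\le(1+C\eta)\Big(\frac{M_c}{\mu_*}\Big)^\sigma\Sigma+\frac{C_\eta M_0^2}R .
\end{equation}
In case (P) we have $\sigma=1/N$, and $\sigma g(N+\phi)\le(M_c/\mu_*)^\sigma w$ by the definitions of $w$ and $\mu_*$. So \eqref{NS} follows from \eqref{down} with $x'=x$.

In case (H), consider first the pairs with $|x-x'|\le\eta^2|x|$. For these, $\max\{g(|x|),g(|x'|)\}\le(1+\eta^2)w(|x|)$. By \eqref{down} they contribute at most $2(1+C\eta)\Sigma$ to $\mathcal N_R(u)$. For the other pairs, $\max\{|x|,|x'|\}\le2\eta^{-2}|x-x'|$. By \eqref{weights} they contribute at most $2\eta^{-2}M_0^2/R$. This proves \eqref{NS}.

Lemma \ref{vir}, \eqref{sum} and \eqref{NS} give
$$S_R(u)\le E(u)-\Big[1-(1+C\eta)\Big(\frac\mu{\mu_*}\Big)^\sigma\Big]\int_\HH w|\nabla U|^2+\frac AR .$$
For small $\eta$ the bracket is at least $\theta$. Since $w\ge g$, the proof is complete.
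\end{proof}

The next lemma describes functions outside the well whose mass is almost critical.

\begin{lem}\label{compact}
Let $q=1$ and $\eps>0$. There are $\delta\in(0,1]$ and $L\ge1$ with the following property. Let $u\in H^{1/2}\setminus\{0\}$ satisfy $J(u)\le0$ and $M(u)\le M_c+\delta$, and put $\lambda=1/K(u)$. Then there are $\vartheta\in\R$ and $x_0\in\R^N$ such that
\begin{equation}\label{three}
\|\im(e^{-i\vartheta}u)\|_2\le\eps,\qquad\int_{|x-x_0|\ge L\lambda}|u|^2\le\eps,\qquad\sup_y\int_{B(y,\lambda/L)}|u|^2\le\eps .
\end{equation}
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_n$ for $\delta=1/n$ and $L=n$. After rescaling, $K(u_n)=1\le\Pi(u_n)$. By \eqref{GNc}, $M(u_n)\to M_c$ and $\Pi(u_n)\to1$.

We use two standard facts about bounded sequences in $H^{1/2}$; see \cite{Lio,BL} and, for the fractional and nonlocal versions, \cite{BFV}. First, suppose that every sequence of translates tends weakly to zero. Then the sequence tends to zero in $L^r$ for $2<r<2N/(N-1)$, and hence $\Pi$ tends to zero along it. In case (H) the last step uses $\Pi(u)\le C\|u\|_{12/5}^4$. Second, if $u_n\to v$ weakly and almost everywhere, then $\Pi(u_n)=\Pi(v)+\Pi(u_n-v)+o(1)$.

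By the first fact, after translating and passing to a subsequence, $u_n\to v\ne0$ weakly and almost everywhere. Put $s=M(v)/M_c\in(0,1]$ and $k=K(v)\in(0,1]$. Then $M(u_n-v)\to(1-s)M_c$ and $K(u_n-v)\to1-k$. The second fact and \eqref{GNc} give
$$1\le s^\sigma k+(1-s)^\sigma(1-k).$$
Since $(1-s)^\sigma<1$, this forces $k=s=1$. Thus $u_n\to v$ strongly in $H^{1/2}$, and $\Pi(v)=1$.

By \eqref{GNc}, $K(|v|)\ge\Pi(|v|)=K(v)$. On the other hand,
$$K(v)=c_N\iint\frac{|v(x)-v(x')|^2}{|x-x'|^{N+1}}\,dx\,dx' .$$
It follows that $|v(x)-v(x')|=\big||v(x)|-|v(x')|\big|$ almost everywhere. So $v=e^{i\vartheta}|v|$ for a constant $\vartheta$. Strong convergence in $L^2$ now shows that the translated $u_n$ satisfy \eqref{three} with $\lambda=1$, $L=n$ and $x_0=0$ for large $n$. This is a contradiction.
\end{proof}

\subsection{The radial case with $q>1$}

\begin{prop}\label{super}
In case {\rm(P)}, let $N\ge2$, $1/N<\sigma<1$ and $\gamma=(N-1)\sigma/(1-\sigma)$. For $\eps>0$ and $M>0$ there is $A=A(\eps,M)$ such that
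$$S_R(u)\le qE(u)+\eps|E(u)|-(q-1-\eps)K_m(u)-G_R(u)+A(R^{-1}+R^{-\gamma})$$
for all $R>0$ and all radial $u\in H^1\cap L^{2p}$ of mass $M$.
\end{prop}

\begin{proof}
We first prove an estimate of Strauss type:
\begin{equation}\label{strauss}
\int_{|x|>\ell}|u|^{p+1}dx\le C\ell^{-(N-1)\sigma}M\,K(u)^\sigma,\qquad\ell>0 .
\end{equation}
Let $W=e^{-\tau D_0}u$, which depends only on $r=|x|$ and $\tau$. Hardy's inequality in dimension $N+1\ge3$, applied to the even reflection of $W$, gives
$$\int_\HH\big(|\nabla W|^2+\rho^{-2}|W|^2\big)\le CK(u).$$
Choose $\zeta(r,\tau)$ with values in $[0,1]$, equal to $1$ on $[\ell,2\ell]\times\{0\}$, supported in $[\ell/2,4\ell]\times[0,\ell]$, and with $|\nabla\zeta|\le C/\ell$. We apply \eqref{GN} and \eqref{trace} in dimension one to $\zeta W$:
\begin{align*}
\int_\ell^{2\ell}|u|^{p+1}dr&\le C\Big(\int_{\ell/2}^{4\ell}|u|^2dr\Big)\Big(\iint|\nabla(\zeta W)|^2dr\,d\tau\Big)^\sigma\\
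&\le C\ell^{1-N}M\,\big(\ell^{1-N}K(u)\big)^\sigma .
\end{align*}
Multiplying by $\ell^{N-1}$ and summing over dyadic annuli gives \eqref{strauss}.

Let $\eps_1>0$. Since $g\le\eps_1$ for $|x|\le\eps_1R$, estimate \eqref{strauss} and Young's inequality yield
\begin{align*}
\mathcal N_R(u)&\le C\eps_1\Pi(u)+C(\eps_1R)^{-(N-1)\sigma}MK(u)^\sigma\\
&\le C\eps_1\big(\Pi(u)+K(u)\big)+C_{\eps_1,M}R^{-\gamma}.
\end{align*}
Now $\Pi+K\le2K_m+|E|$ and $K_m-q\Pi=qE-(q-1)K_m$. For small $\eps_1$, the claim follows from Lemma \ref{vir}.
\end{proof}

\section{Proofs of main results}

\subsection{Invariant sets and a blow-up criterion}

\noindent{\bf Proof of Proposition \ref{inv}.} Since $J(u(t))\le E<d(M)$, the continuous function $I(u(t))$ has no zero. Let $v=u(t)$. If $I(v)<0$, then by \eqref{fiber} there is $\lambda\in(0,1)$ with $I(v_\lambda)=0$. Hence
$$d(M)\le J(v_\lambda)=(1-1/q)\lambda K(v)<(1-1/q)K(v).$$
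If $I(v)>0$, then $(1-1/q)K(v)<J(v)<d(M)$. \hfill$\Box$

\medskip
All three theorems rest on the following criterion. We write $e_+=\max\{e,0\}$.

\begin{prop}\label{criterion}
Let $0<\theta\le1$, $0\le\kappa\le\theta/16$, $\gamma\ge1$, $A>0$ and $e_0\in\R$. Let $u$ be a solution on $[0,T)$, and let $z:[0,T)\to\R^N$ be $\kappa$-Lipschitz. Suppose that $v(t)=u(t,\cdot+z(t))$ satisfies
\begin{equation}\label{hyp}
S_R(v(t))\le e_0-\theta G_R(v(t))+A(R^{-1}+R^{-\gamma})\qquad\text{for all }t\in[0,T),\ R>0 .
\end{equation}
Put $e=e_0+\kappa|P|$ and $b(R)=(A+C_0M)(R^{-1}+R^{-\gamma})$, where $C_0$ is a large constant depending only on $N$.

{\rm(i)} If for some $t_1\in[0,T)$ and $R_0>0$
\begin{equation}\label{trigger}
-V_{R_0}(v(t_1))>\frac8\theta R_0\big(e_++b(R_0)\big),
\end{equation}
then $T\le t_1+8\gamma R_0/\theta$.

{\rm(ii)} If $e<0$ and $R_0$ is defined by $b(R_0)=|e|/2$, then
\begin{equation}\label{life}
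T\le\frac{4R_0K_m(u_0)+CM}{|e|}+\frac{8(1+\gamma)R_0}\theta .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step} 1: \emph{the differential inequality.} The symmetry of $-i\Lambda_R$ gives
$$V_R(u(t'))-V_R(u(t))=\re\big\langle u(t')-u(t),\,-i\Lambda_R(u(t')+u(t))\big\rangle .$$
By \eqref{class} and \eqref{eq}, it follows that $\frac d{dt}V_R(u(t))=S_R(u(t))$. The same holds for every fixed translate of $u$. The field $X_R(x)$ has bounded continuous derivatives in $R$ and $x$, and $j(u(t))$ is continuous in $L^1$. Thus
$$(t,R,z)\longmapsto\int X_R(x-z)\cdot j(u(t))\,dx$$
is a $C^1$ function.

Let $\beta=\theta/(8\gamma)$, and let $R(t)>0$ be Lipschitz with $|R'|\le\beta$. Then $\psi(t)=-V_{R(t)}(v(t))$ is locally Lipschitz. For almost every $t$,
$$\psi'=-S_R(v)-R'\int\partial_RX_R\cdot j(v)\,dx+\int(z'\cdot\nabla)X_R\cdot j(v)\,dx .$$
By \eqref{hyp}, \eqref{m2} and \eqref{m3},
$$\psi'\ge-e+(\theta-2\beta-4\kappa)G_R(v)-A(R^{-1}+R^{-\gamma})-CM/R .$$
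Here $\theta-2\beta-4\kappa\ge\theta/2$. By \eqref{m1}, $G_R(v)\ge(|\psi|-CM)/(2R)$. Therefore
\begin{equation}\label{ode}
\psi'\ge\frac\theta4\,\frac{|\psi|}R-e-b(R).
\end{equation}

\emph{Step} 2: \emph{proof of} (i). Let $t_2=t_1+R_0/\beta$, and suppose that $T>t_2$. On $[t_1,t_2)$ take
$$R(t)=\beta(t_2-t),\qquad\Psi=R^{\gamma-1}\psi .$$
We have $\beta(\gamma-1)\le\theta/8$, and $R^\gamma(e_++b(R))$ is nondecreasing in $R$. So \eqref{ode} gives
$$R\Psi'=R^\gamma\psi'-\beta(\gamma-1)\Psi\ge\frac\theta8|\Psi|-R_0^\gamma\big(e_++b(R_0)\big).$$
By \eqref{trigger}, $\Psi(t_1)>0$ and the right side is positive at $t_1$. A continuity argument shows that $\Psi(t)\ge\Psi(t_1)>0$ on $[t_1,t_2)$.

However, $|X_R|\le R$, and $u$ is bounded in $H^1$ on $[t_1,t_2]$. Hence
$$|\Psi(t)|\le R(t)^\gamma\|u(t)\|_2\|\nabla u(t)\|_2\to0\qquad\text{as }t\to t_2 .$$
This contradiction proves (i).

\emph{Step} 3: \emph{proof of} (ii). Take $R(t)\equiv R_0$. Then \eqref{ode} gives $\psi'\ge|e|/2$, and the right side of \eqref{trigger} equals $4R_0|e|/\theta$. So \eqref{trigger} holds at every $t_1<T$ with
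$$t_1>\frac{2|\psi(0)|}{|e|}+\frac{8R_0}\theta .$$
By \eqref{m1} and \eqref{LP}, $|\psi(0)|\le2R_0K_m(u_0)+CM$. Now \eqref{life} follows from (i).
\end{proof}

\subsection{The symmetric case}

In this subsection we use Proposition \ref{criterion} with $z=0$ and $\kappa=0$.

\medskip
\noindent{\bf Proof of Theorem \ref{rad}.} \emph{Case} $q=1$. Here $\gamma=1$. The ball $B(y,\eta|y|)$ lies in a cone with vertex $0$ and half-angle $\arcsin\eta$. A radial function of mass $M$ therefore has mass at most $C\eta^{N-1}M$ in this ball. Since $N\ge2$, there is $\eta=\eta(M)$ such that $u(t)\in\mathcal A(\mu_*/2,\eta)$ for all $t$.

By Proposition \ref{crit}, \eqref{hyp} holds with $e_0=E$, $\theta=\theta(N)$ and $A=A(N,M)$. Proposition \ref{criterion}(ii) proves the case $(h1)$. If $B$ is large, $(h3)$ implies \eqref{trigger} with $t_1=0$, and Proposition \ref{criterion}(i) applies.

\emph{Case} $q>1$. Apply Proposition \ref{super} with $\eps=\min\{q-1,1/2\}$. Then \eqref{hyp} holds with
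$$\theta=1,\qquad e_0=qE+\tfrac12|E|,\qquad A=A(N,p,M).$$
If $E<0$, then $e_0<0$, which proves the case $(h1)$. For large $B$, $(h3)$ again implies \eqref{trigger}.

Assume $(h2)$, and let $0<\eps<q-1$. Proposition \ref{super}, the lower bound \eqref{low} and $K_m\ge K$ give \eqref{hyp} with $\theta=1$ and
$$e_0=(q+\eps)E-\frac{q-1-\eps}{q-1}\,q\,d(M).$$
As $\eps\to0$ this tends to $q(E-d(M))<0$. We fix $\eps$ with $e_0<0$ and apply Proposition \ref{criterion}(ii). \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{even}.} Each interval $B(y,|y|/2)$ lies in one of the two half-lines, and $|u(t)|$ is even. Hence $u(t)\in\mathcal A(M/2,1/2)$. Since $M/2<M_c=\mu_*$, Proposition \ref{crit} gives \eqref{hyp} with $e_0=E<0$ and $\gamma=1$. Proposition \ref{criterion}(ii) completes the proof. \hfill$\Box$

\subsection{The mass-critical case without symmetry}

We need an elementary commutator bound. Fix a smooth $\chi:\R^N\to[0,1]$, equal to $1$ on $B(0,1/4)$ and supported in $B(0,1/2)$. Let $\varphi(x)=\chi((x-y)/\ell)$. The symbol $\sqrt{|\xi|^2+m^2}$ is $1$-Lipschitz, so Young's convolution inequality in Fourier space gives
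\begin{equation}\label{comm}
\|[D_m,\varphi]\|_{L^2\to L^2}\le C\int|\xi||\hat\varphi(\xi)|\,d\xi\le C/\ell .
\end{equation}

\noindent{\bf Proof of Theorem \ref{nonrad}.} Let $\theta$ be given by Proposition \ref{crit} for $\mu=\mu_*/2$. Decreasing $\kappa$ only weakens the hypothesis, so we may assume $\kappa\le\theta/16$. Let $0<\eps\le\min\{\mu_*/2,M_c/4\}$; it will be fixed in Step 2. Let $\delta$ and $L$ be given by Lemma \ref{compact}.

Let $u$ satisfy \eqref{cond}. Then $J(u(t))\le E<0$, and $M_c<M\le M_c+1$. For each $t\in[0,T)$ put $\lambda(t)=1/K(u(t))$, and choose $\vartheta(t)$ and $x_0(t)$ as in \eqref{three}. No regularity in $t$ is required of these choices.

\emph{Step} 1: \emph{the mass moves slowly.} At a fixed time write $e^{-i\vartheta}u=f+ih$ with $f$ and $h$ real. The operator $D_m$ preserves real functions, and $\bar uF(u)$ is real. Hence
$$\frac d{dt}\int\varphi|u|^2dx=2\im\langle\varphi u,D_mu\rangle=2\langle[D_m,\varphi]f,h\rangle .$$
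Since $\|h\|_2\le\eps$, \eqref{comm} gives
\begin{equation}\label{flux}
\Big|\frac d{dt}\int\varphi|u|^2dx\Big|\le\frac{C\eps}\ell .
\end{equation}
We claim that, with $C_1$ depending only on $N$ and $F$,
\begin{equation}\label{disp}
|x_0(t)-x_0(s)|\le4L\big(\lambda(t)+\lambda(s)\big)+C_1\eps|t-s|,\qquad s,t\in[0,T).
\end{equation}
Let $\ell=|x_0(t)-x_0(s)|$. We may assume $\ell>4L(\lambda(t)+\lambda(s))$. Take $\varphi$ with this $\ell$ and with $y=x_0(s)$. Then $\varphi=1$ on $B(x_0(s),L\lambda(s))$ and $\varphi=0$ on $B(x_0(t),L\lambda(t))$. By \eqref{three} and \eqref{flux},
$$\frac{M_c}2\le M-2\eps\le\int\varphi|u(s)|^2dx-\int\varphi|u(t)|^2dx\le\frac{C\eps|t-s|}\ell .$$
This proves \eqref{disp}.

\emph{Step} 2: \emph{a Lipschitz centre.} Fix $\eps$ so that also $\sqrt NC_1\eps\le\kappa$. For $k=1,\dots,N$ define
$$z_k(t)=\inf_{s\in[0,T)}\big\{x_{0,k}(s)+4L\lambda(s)+C_1\eps|t-s|\big\}.$$
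The choice $s=t$ gives $z_k(t)\le x_{0,k}(t)+4L\lambda(t)$. Estimate \eqref{disp} gives $z_k(t)\ge x_{0,k}(t)-4L\lambda(t)$. So $z_k$ is finite, and it is $C_1\eps$-Lipschitz as an infimum of such functions. Thus $z=(z_1,\dots,z_N)$ is $\kappa$-Lipschitz. With $L'=(4\sqrt N+1)L$, we get from \eqref{three}
\begin{equation}\label{tail}
\int_{|x-z(t)|\ge L'\lambda(t)}|u(t)|^2dx\le\eps .
\end{equation}

\emph{Step} 3: \emph{conclusion.} Let $\eta=1/(2LL')\le1/2$, and consider a ball $B(z(t)+y,\eta|y|)$. If $|y|\ge2L'\lambda(t)$, it lies in the region of integration in \eqref{tail}. Otherwise its radius is less than $\lambda(t)/L$, and the last bound in \eqref{three} applies. In both cases it carries mass at most $\eps$. Hence
$$u(t,\cdot+z(t))\in\mathcal A(\mu_*/2,\eta)\qquad\text{for all }t\in[0,T).$$
By Proposition \ref{crit}, \eqref{hyp} holds with $e_0=E$, $\gamma=1$ and a constant $A$ depending only on $N$, $F$ and $\kappa$. Since $E+\kappa|P|<0$, Proposition \ref{criterion}(ii) gives $T<\infty$, with the bound \eqref{life}. \hfill$\Box$

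\medskip
\noindent{\bf Proof of Corollary \ref{boson}.} The functionals $M$, $E$, $P$ and $K_m$ are continuous on $H^{1/2}$. So \eqref{cond} defines an open set. Choose $u_{0,n}\in H^1$ converging to $u_0$ in $H^{1/2}$. For large $n$ they satisfy \eqref{cond}, and by \eqref{life} their lifespans are bounded uniformly in $n$. These are also their lifespans in $H^{1/2}$.

Since $F$ is locally Lipschitz on $H^{1/2}$, the lifespan is lower semicontinuous on that space. Hence $u_0$ has a finite lifespan, and its $H^{1/2}$ norm blows up by \cite{Le}. The assertion about masses is Proposition \ref{data1} below. \hfill$\Box$

\section{Compatibility of the assumptions for main theorems}

\emph{Initial data for Theorems} \ref{even} \emph{and} \ref{nonrad}, \emph{and for} $(h1)$ \emph{when} $q=1$:

\begin{prop}\label{data1}
If $q=1$, then for every $M>M_c$ there is a real radial $u_0\in C_c^\infty$ with $M(u_0)=M$, $P(u_0)=0$ and $E(u_0)<0$.
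\end{prop}

\begin{proof}
By the optimality of $M_c$ in \eqref{GNc}, some $f\in H^{1/2}$ of mass $M$ has $J(f)<0$. Symmetric decreasing rearrangement does not increase $K$ and does not decrease $\Pi$. By density we may therefore take $f$ real, radial and in $C_c^\infty$. Since $K_m\le K+mM$, we have $E(f_\lambda)\le\lambda J(f)+mM<0$ for large $\lambda$. The momentum of a real function is zero.
\end{proof}

\emph{Initial data for the remaining cases of Theorem} \ref{rad}:

\begin{prop}
Let $N$ and $p$ be as in Theorem $\ref{rad}$. Let $M>0$, with $M>M_c$ if $q=1$.

{\rm(1)} If $q>1$, there are radial data in $C_c^\infty$ of mass $M$ satisfying $(h1)$. If also $p\le1+2/(N-1)$, there are such data satisfying $(h2)$.

{\rm(2)} For every $E_0\in\R$ there are radial data in $C_c^\infty$ of mass $M$ and energy $E_0$ satisfying $(h3)$.
\end{prop}

\begin{proof}
(1) Let $f\in C_c^\infty$ be radial, of mass $M$. The energy $E(f_\lambda)$ is positive for small $\lambda$ and tends to $-\infty$ as $\lambda\to\infty$. This gives $(h1)$. It also gives a $\lambda$ with $E(f_\lambda)=0$. There $I=qJ-(q-1)K<0$, so $(h2)$ holds.

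(2) By (1) or the proof of Proposition \ref{data1}, there is a real radial $f\in C_c^\infty(B(0,1))$ with $M(f)<M$ and $E(f_\lambda)\to-\infty$. Choose a real radial $h\in C_c^\infty(\{2<|x|<3\})$ of mass $M-M(f)$. Put
$$u_0=f_\lambda+e^{-ik|x|}h,\qquad\lambda\ge1,\ k\ge0 .$$
The two supports are disjoint, so $M(u_0)=M$. Estimate \eqref{comm} with $y=0$ and $\ell=4$ bounds the cross term in $K_m(u_0)$. Thus, uniformly in $\lambda$ and $k$,
$$E(u_0)=E(f_\lambda)+K_m(e^{-ik|x|}h)+O(1).$$
The second term is continuous in $k$. It tends to infinity with $k$ by Rellich's theorem, because $e^{-ik|x|}h$ has fixed support and mass and tends weakly to zero. So for each large $\lambda$ there is $k(\lambda)$ with $E(u_0)=E_0$, and $k(\lambda)\to\infty$. Finally,
$$-V_1(u_0)=k(\lambda)\int\frac{|x|}{1+|x|}\,h^2dx\to\infty .$$
Hence $(h3)$ holds with $R=1$ for large $\lambda$.
\end{proof}

\end{document}
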